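\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\C}{\mathbb C}
\newcommand{\op}{\operatorname}
\newcommand{\mc}{\mathcal}
\newcommand{\PV}{\mathrm{PV}}
\newcommand{\E}{\mathscr E}
\newcommand{\Ool}{\mathscr O_{loc}}
\newcommand{\g}{\mathfrak g}
\newcommand{\F}{\mathbf F}
\newcommand{\D}{\mathbf D}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Obs}{Obs}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

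\title[Quantum BCOV theory]{Existence and uniqueness of quantum BCOV theory on Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Mirror symmetry predicts that the Gromov-Witten invariants of a Calabi-Yau manifold, in every genus, are determined by the complex geometry of its mirror $X$. In genus $0$ the relevant geometry is Hodge theory. For higher genus, Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV} proposed a quantum field theory on $X$ whose loop expansion is the genus expansion.

This theory is non-renormalizable. At each order there may be an anomaly, and there may be new coupling constants. Before its correlators can be called invariants of $X$, one has to know both that a quantization exists and that a natural condition singles it out. In this paper we prove both statements, in every dimension.

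\subsection{}
Costello and Li \cite{CL12} extended the classical BCOV theory to any dimension $d$, and defined its quantizations in the formalism of \cite{Cos11}. Their main theorem concerns $d=1$: an elliptic curve has a unique quantization satisfying the dilaton equation, and this quantization satisfies the Virasoro constraints. Li \cite{Li11,Li23} computed it and proved mirror symmetry for it.

In higher dimension, Costello and Li \cite{CL15} showed that BCOV theory coupled to holomorphic Chern-Simons theory has a unique quantization on $\C^d$, for odd $d$. There the uniqueness comes from a cancellation between the open and closed sectors. Recently Li and Wang \cite{LW2} constructed an explicit quantization on $\C^d$ for all $d$. They have also announced a quantization on every compact Calabi-Yau manifold \cite{LW1}, with the proof to appear. To our knowledge, no uniqueness theorem for BCOV theory by itself was known in any dimension $d\ge2$.

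\subsection{}
Our first result is the following.

\begin{theorem*}
Let $X$ be a compact Calabi-Yau manifold of dimension $d\ge 2$. Then BCOV theory on $X$ has a quantization satisfying the dilaton equation, and any two such quantizations are homotopic. More precisely, the space of quantizations equipped with a dilaton homotopy is contractible.
\end{theorem*}

The proof is in section \ref{sec:main}. For existence we use the flat-space theorem of \cite{LW2}, and show that a local solution forces a global one. Uniqueness is independent of \cite{LW1,LW2}. It implies that the quantization announced in \cite{LW1} agrees with ours as soon as it satisfies the dilaton equation. The dilaton equation cannot be omitted: without it, uniqueness fails on every such $X$ (Proposition \ref{prop:sharp}).

\subsection{}
The second half of the theorem of Costello and Li also extends. It gives the $B$-model analogue of the Virasoro conjecture of \cite{EHX}.

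\begin{theorem*}
This quantization satisfies the string equation, and its partition function satisfies all the Virasoro constraints.
\end{theorem*}

The proof is in section \ref{sec:virasoro}. Obstruction theory reduces it to the vanishing of two one-loop anomalies which depend only on $d$. We compute the first on the crepant resolution of $\C^d/\mathbb Z_d$, and deduce the second from it.

\subsection{}
Both theorems rest on a vanishing theorem for the Lie algebra cohomology of polyvector fields on the formal $d$-disc (Theorem \ref{thm:vanishing}), which is proved in the Appendix. Among the polyvector fields are the functions. We regard a cochain as depending on a function $f$, and localize in $f$. Where $f$ has no critical point, there is essentially no cohomology in the relevant weights. The critical locus contributes nothing below degree $2d$. A class of degree $2d$ is a Grothendieck residue, and is determined by its values at Morse critical points. A Morse function can be made quadratic in all variables but one, and this leaves an elementary question about the Hopf equation $\dot u=uu_x$.

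\tableofcontents

\section{Quantization}\label{sec:quant}

In this section we fix notation and recall what we need from \cite{CL12,Cos11}. A Calabi-Yau manifold is a connected K\"ahler manifold $X$ with a holomorphic volume form $\Omega$. Its dimension is $d\ge2$, and it is compact only when we say so. As in \cite{Cos11}, functionals and master equations are taken modulo terms which do not depend on the fields.

\subsection{}
Let $\PV^{i,j}(X)=\Omega^{0,j}(X,\wedge^iTX)$, with trace $\Tr\alpha=\int(\alpha\vee\Omega)\wedge\Omega$. Contraction with $\Omega$ identifies polyvector fields with forms. We use it to transport the operators $\partial$, $\dbar^*$ and $\Box=[\dbar,\dbar^*]$, so that $\dbar^*$ anticommutes with $\partial$. The fields are
$$\E=\PV(X)[[t]][2],\qquad Q=\dbar-t\partial,$$
with $t$ of degree $2$. The classical interaction $I$ has Taylor coefficients
$$I_n(t^{k_1}\alpha_1,\dots,t^{k_n}\alpha_n)=\ip{\tau_{k_1}\cdots\tau_{k_n}}\Tr(\alpha_1\cdots\alpha_n),\qquad n\ge3,$$
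where $\ip{\tau_{k_1}\cdots\tau_{k_n}}=\int_{\overline{\mc M}_{0,n}}\prod\psi_i^{k_i}$. A field in $t^k\PV^{i,*}$ has Hodge weight $k+i-1$. A functional has Hodge weight $b$ if it is supported on inputs of total weight $-b$. We set
$$b_g=(d-3)(g-1).$$

Let $K_L$ be the heat kernel of $\Box$. Let $\Delta_L$ be contraction with $\Pi_L=(\partial\otimes1)K_L$, and $\partial_{P(\eps,L)}$ contraction with $P(\eps,L)=\int_\eps^L(\dbar^*\otimes1)\Pi_u\,\d u$. Then
\begin{equation}\label{eq:homotopy}
[Q,\partial_{P(\eps,L)}]=\Delta_\eps-\Delta_L .
\end{equation}
A \emph{quantization} \cite[\S3]{CL12} is a family $F[L]=\sum\hbar^gF_g[L]$ satisfying the renormalization group equation and the quantum master equation,
$$e^{F[L]/\hbar}=e^{\hbar\partial_{P(\eps,L)}}e^{F[\eps]/\hbar},\qquad (Q+\hbar\Delta_L)e^{F[L]/\hbar}=0 .$$
One requires that $F[L]$ is asymptotically local as $L\to0$, that $F_0[L]\to I$, and that $F_g$ has Hodge weight $b_g$ and degree $2b_g$. Homotopies are families over the algebras of forms on simplices.

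\subsection{}
Let $\op{Eu}$ be the Euler derivation on functionals, and put
$$\partial_{Dil}=\partial_{t\cdot1}-\op{Eu},\qquad \D=\partial_{Dil}-2\hbar\partial_\hbar .$$
The operator $\D$ commutes with $Q$, $\hbar\Delta_L$ and $\hbar\partial_{P(\eps,L)}$. Let $\sigma$ be a parameter of degree $1$.

\begin{definition}
A \emph{dilaton quantization} is a family $\F=F+\sigma G$, with $G$ divisible by $\hbar$, which satisfies the axioms above with the master equation replaced by
$$(Q+\hbar\Delta_L+\sigma\D)e^{\F[L]/\hbar}=0 .$$
These form a simplicial set $\op{Quant}^{Dil}(X)$. A quantization $F$ \emph{satisfies the dilaton equation} if such a $G$ exists.
\end{definition}

This is the dilaton axiom of \cite[\S3]{CL12}, and $G$ is the dilaton homotopy.

\begin{definition}
For $U\subset X$ open, $\Obs_{g,m}(U)$ is the part of Hodge weight $b=b_g+m$ of the complex of local functionals
$$\bigl(\Ool(\E(U))[\sigma],\ Q+\{I,-\}+\sigma(\partial_{Dil}+2-2g)\bigr),$$
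shifted so that functionals of degree $2b$ lie in degree $0$.
\end{definition}

\subsection{}
We use the following results of \cite[Chapter 5, \S\S10--14]{Cos11}, in the form in which they are applied to BCOV theory in \cite[\S\S3, 7]{CL12}.
\begin{enumerate}
\item[(O1)] Quantizations restrict to open subsets, and those on $U$ depend only on the geometry of $U$. Translation-invariant quantizations on $\C^d$, defined with the Euclidean heat kernel, restrict in the same way.
\item[(O2)] Given a quantization modulo $\hbar^g$, the genus $g$ terms satisfying the renormalization group and locality axioms form a torsor for the local functionals. The failure of the master equation is a local cocycle, and the torsor action changes it by a coboundary. The same holds on $\C^d$ with everything translation-invariant.
\item[(O3)] Thus a dilaton quantization on $U$ modulo $\hbar^g$ has an obstruction class in $H^1(\Obs_{g,0}(U))$. This class is homotopy invariant, is compatible with restriction, and vanishes exactly when an extension modulo $\hbar^{g+1}$ exists. Forgetting the genus $g$ term is a fibration, whose non-empty fibres have $\pi_i\cong H^{-i}(\Obs_{g,0}(U))$.
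\item[(O4)] For compact $X$, the homotopy type of $\op{Quant}^{Dil}(X)$ is independent of the K\"ahler metric.
\end{enumerate}
The proofs of (O1)--(O3) use the classical master equation, the identity \eqref{eq:homotopy}, and the fact that $\Pi_L$ is a differential operator applied to $K_L$. They allow nilpotent parameters. We will use them in this generality in section \ref{sec:virasoro}.

\section{The obstruction complex}

In this section we determine the low-degree cohomology of $\Obs_{g,m}$, assuming the result of the Appendix.

\subsection{}
Let $R=\C[[z_1,\dots,z_d]][\theta_1,\dots,\theta_d]$ be the algebra of polyvector fields on the formal disc, with $\partial=\sum\partial_{z_i}\partial_{\theta_i}$. The differential $Q+\{I,-\}$ makes the holomorphic jets of fields into an $L_\infty$ algebra $\g=R[[t]][1]$, with $l_1=-t\partial$ and
$$l_n(t^{k_1}\alpha_1,\dots,t^{k_n}\alpha_n)=\pm\ip{\tau_0\tau_{k_1}\cdots\tau_{k_n}}\partial(\alpha_1\cdots\alpha_n),\qquad n\ge2 .$$
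This vanishes unless $\sum k_i=n-2$.

Cochains of $\g$ are series in the coordinates dual to the monomials $t^mz^\alpha\theta^J$. We give such a coordinate
$$\text{degree } k=|J|,\quad \text{scaling weight } a=|\alpha|-|J|,\quad \text{Hodge weight } b=1-m-|J|.$$
The usual cohomological degree is $k+2b$. The differential raises $k$ by one and preserves $a$ and $b$. Let $H^k_{a,b}(\g)$ denote the cohomology of the complex $C^*_{red}(\g)$ of cochains modulo constants, with these gradings.

\begin{theorem}\label{thm:vanishing}
Let $d\ge2$.
\begin{enumerate}
\item If $a\ge0$, then $H^k_{a,b}(\g)$ vanishes for $k<2d$ and is finite-dimensional for $k=2d,\,2d+1$.
\item Let $g\ge1$, $a=2d(g-1)$ and $b=b_g+m$. Then $H^{2d}_{a,b}(\g)=0$ if $m\le2g-2$. If $g=1$, this space has dimension at most $1$ for every $m$.
\end{enumerate}
\end{theorem}

\subsection{}
Let $W$ act on cochains of scaling weight $a$ by $a$. It is induced by the Lie derivative $L_E$ along the Euler field $E=\sum z_i\theta_i$. For $d=1$ the idea of the next lemma is in the Appendix of \cite{CL12}.

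\begin{lemma}\label{lem:dilaton}
On $C^*_{red}(\g)$, the operator $\partial_{Dil}$ is homotopic to $W/d$.
\end{lemma}
\begin{proof}
Consider the formal cone $\mc L=\{-te^{h/t}\mid h\in R[[t]]\}$ in $R((t))$. Write $[x]_+$ for the part of $x$ in $R[[t]]$. By \cite[\S6]{CL12}, the map $x\mapsto[x]_++t$ identifies $\mc L$ with $\g[1]$, and the linear vector field $-t\partial$ with the Chevalley-Eilenberg differential. Multiplication by $E/t$ is an odd vector field tangent to $\mc L$, and
$$[t\partial,E/t]=d\cdot\op{Id}+L_E .$$
The vector field $\op{Id}$ on $\mc L$ corresponds to $\op{Eu}-\partial_{t\cdot1}=-\partial_{Dil}$. So $W-d\,\partial_{Dil}$ is null-homotopic.
\end{proof}

\begin{proposition}\label{prop:obs}
Let $g\ge1$, let $U$ be a Calabi-Yau manifold, and let $U'\subset U$ be open and non-empty.
\begin{enumerate}
\item $H^i(\Obs_{g,m}(U))=0$ for $i<0$.
\item If $m\le2g-2$, then $H^0(\Obs_{g,m}(U))=0$, and restriction to $U'$ is injective on $H^1$.
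\item $H^0(\Obs_{1,m}(U))$ has dimension at most $1$, and restriction to $U'$ is injective on it.
\end{enumerate}
\end{proposition}
\begin{proof}
By \cite[Chapter 5, \S6]{Cos11}, local functionals are resolved by the de Rham complex of the $D$-module of reduced cochains on jets of fields. Hence
$$\Obs_{g,m}(U)\simeq\Omega^*(U,\mc C)[2d],$$
where $\mc C$ is the weight $b=b_g+m$ part of that module, with $\sigma$ adjoined and the same shift. The differential of $\mc C$ is $C^\infty$-linear. In coordinates with $\Omega=\d z_1\cdots\d z_d$, it has constant coefficients.

By the formal Dolbeault lemma and Lemma \ref{lem:dilaton}, the fibre of $\mc C$ is quasi-isomorphic to $C^*_{red}(\g)_b[\sigma]$ with differential $\d+\sigma(W/d+2-2g)$. The operator $W/d+2-2g$ is diagonal, and is invertible away from scaling weight $a=2d(g-1)$. So the fibre has cohomology $H^*_{a,b}(\g)[\sigma]$.

These reductions hold with coefficients in any vector space $V$, such as a space of smooth functions. In weight $(a,b)$ the resulting cochain complex is $\op{Hom}(C_*,V)$ for a fixed chain complex $C_*$. By Theorem \ref{thm:vanishing}, the cohomology sheaves $\mc H^k(\mc C)$ therefore vanish for $k<2d$. For $k=2d,2d+1$ they are vector bundles of finite rank with flat connection.

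Now filter by form degree, and use that global sections are exact on $C^\infty$-modules. We find that there is no cohomology in negative degrees, and that $H^0$ is the space of flat sections of $\mc H^{2d}(\mc C)$. If that bundle is zero, $H^1$ is the space of flat sections of $\mc H^{2d+1}(\mc C)$. A flat section on a connected manifold is determined by its value at one point, so the claims follow from Theorem \ref{thm:vanishing}(2).
\end{proof}

\section{Quantization on a Calabi-Yau manifold}\label{sec:main}

This section contains the proof of our first theorem.

\begin{theorem}\label{thm:main}
If $X$ is a compact Calabi-Yau manifold, then $\op{Quant}^{Dil}(X)$ is non-empty and contractible.
\end{theorem}

\subsection{}
We begin with uniqueness, which does not need compactness.

\begin{proposition}\label{prop:unique}
On any Calabi-Yau manifold, the space of dilaton quantizations is empty or contractible. The same holds modulo any power of $\hbar$.
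\end{proposition}
\begin{proof}
Modulo $\hbar$ the space is a point. By Proposition \ref{prop:obs}, $H^i(\Obs_{g,0})=0$ for all $i\le0$ and $g\ge1$. By (O3) and induction, each stage of the tower is empty or contractible. The limit of a tower of fibrations between contractible spaces is contractible.
\end{proof}

\subsection{}
For existence we need one local solution.

\begin{theorem}[Li-Wang {\cite[Theorem 3.11]{LW2}}]\label{thm:LW}
On flat $\C^d$ there are local functionals $I^{(g)}$, with $I^{(0)}=I$, whose Taylor coefficients have the form
$$(t^{k_1}\alpha_1,\dots,t^{k_n}\alpha_n)\mapsto\Tr\Bigl(V_{g;k}(\partial_{z_1},\dots,\partial_{z_n})\prod\alpha_i(z_i)\Big|_{z_i=z}\Bigr).$$
Here $V_{g;k}$ is a homogeneous polynomial of degree $2dg$, which is zero unless $\sum k_i=(3-d)g+n-3$. The limit
$$F^{flat}[L]=\lim_{\eps\to0}\hbar\log\Bigl(e^{\hbar\partial_{P(\eps,L)}}\exp\sum\hbar^{g-1}I^{(g)}\Bigr)$$
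exists and satisfies the renormalization group equation and the quantum master equation.
\end{theorem}

Their trace differs from ours by a constant, which is absorbed by rescaling $\hbar$. The condition on $\sum k_i$ gives the weight and degree axioms. The locality axiom holds because $F^{flat}$ is the effective interaction of a local functional, with zero counterterms. Thus $F^{flat}$ is a translation-invariant quantization.

\begin{lemma}\label{lem:flat}
$F^{flat}$ satisfies the dilaton equation.
\end{lemma}
\begin{proof}
Write $F=F^{flat}$. Let $\mc T$ be the space of translation-invariant first-order deformations $G=\sum_{g\ge1}\hbar^gG_g$ of $F$ which satisfy the renormalization group, locality and Hodge weight axioms. It is a complex under $Q+\hbar\Delta_L+\{F[L],-\}_L$. By (O2) it is complete for the genus filtration, and its $g$th graded piece consists of the translation-invariant local functionals of weight $b_g$.

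Let $r(z)=2z$, and define
$$(\rho G)_g[L](\phi)=2^{-2d(g-1)}G_g[L/4](r^*\phi).$$
We have $I^{(g)}(r^*\phi)=2^{2d(g-1)}I^{(g)}(\phi)$ and $(r^*\otimes r^*)P(\eps,L)=2^{-2d}P(\eps/4,L/4)$. Hence $\rho$ fixes $F$ and acts on $\mc T$.

The $g$th graded piece of $\mc T$ is resolved by the translation-invariant de Rham complex of the reduced cochains on jets. Filter this by form degree. The first page is
$$\wedge^p(\d z,\d\bar z)\otimes H^k_{a,b_g}(\g)$$
in degree $p+k-2d$, and $\rho$ acts there by $2^{a-p-2d(g-1)}$. On the part fixed by $\rho$ we have $a=2d(g-1)+p\ge0$. By Theorem \ref{thm:vanishing}, this part vanishes when $p+k\le2d$. Since $\rho$ is diagonal on each graded piece, the homotopy kernel of $\rho-1$ has no cohomology in degrees $\le0$ on each graded piece, and hence on $\mc T$.

In particular every $\rho$-invariant cocycle of degree $0$ in $\mc T$ is exact. The element $\sum\hbar^g(\partial_{Dil}+2-2g)F_g$ is such a cocycle, and a primitive for it gives a dilaton homotopy.
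\end{proof}

\subsection{}
A \emph{flat ball} in $X$ is an open subset identified, together with its metric and volume form, with a ball in $\C^d$. The following local-to-global argument is modelled on the treatment of Chern-Simons theory in \cite[Chapter 5]{Cos11}.

\begin{proposition}\label{prop:exist}
A Calabi-Yau manifold $X$ which contains a flat ball $B$ has a dilaton quantization.
\end{proposition}
\begin{proof}
Let $\F$ be a dilaton quantization on $X$ modulo $\hbar^g$, with obstruction class $o$. By Lemma \ref{lem:flat}, $B$ has a dilaton quantization to all orders. By Proposition \ref{prop:unique}, its reduction modulo $\hbar^g$ is homotopic to $\F|_B$. So $o|_B=0$. By Proposition \ref{prop:obs}(2), $o=0$, and $\F$ extends to the next order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (O4) and Propositions \ref{prop:unique} and \ref{prop:exist}, it suffices to find one K\"ahler metric with a flat ball. Choose local coordinates with $\Omega=\d z_1\cdots\d z_d$. A local K\"ahler potential can be taken to be a Hermitian form plus a remainder $O(|z|^3)$. Cutting off the remainder in a ball of radius $\eps$ changes the metric by $O(\eps)$, so it stays positive. A coordinate change in $SL_d$ and a constant rescaling of the metric make the Hermitian form standard.
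\end{proof}

\subsection{}
Recall that the correlators are the Taylor coefficients of $F[\infty]$ on harmonic fields. They depend only on the homotopy class of $F$, even when the metric varies \cite[\S5]{CL12}. By Theorem \ref{thm:main}, those of a dilaton quantization are invariants of $(X,\Omega)$.

\begin{proposition}\label{prop:sharp}
Without the dilaton equation, every compact $X$ has infinitely many homotopy classes of quantizations.
\end{proposition}
\begin{proof}
If $F$ is a quantization and $c\in\C$, then so is $F[L](\phi+c\hbar\,t^{d-2})$. Indeed, translation by a closed field commutes with $Q$, $\Delta_L$ and $\partial_{P(\eps,L)}$, and $t^{d-2}\cdot1$ has Hodge weight $d-3$ and degree $2d-6$. The genus one correlator with the $d$ inputs $1,\dots,1,\alpha$ changes by $c\ip{\tau_{d-2}\tau_0^d}\Tr\alpha=c\Tr\alpha$.
\end{proof}

\section{Virasoro constraints}\label{sec:virasoro}

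In this section we prove our second theorem. We use Givental's description \cite{Giv01,Giv04} of the Virasoro operators.

\subsection{}
Let $\mc S=\PV(X)((t))[2]$, with the symplectic form $\op{Res}_t\Tr(\alpha(t)\beta(-t))\,\d t$. Write $\mc S=\mc S_+\oplus\mc S_-$, where $\mc S_+=\E$ and $\mc S_-$ consists of the negative powers of $t$. Let $\mu$ act on $\PV^{i,*}$ by $i-d/2$, and set
$$N=t\partial_t+\mu+\tfrac12,\qquad \ell_m=t^{-1}(tN)^{m+1}\quad(m\ge-1).$$
Then $[\ell_m,\ell_n]=(n-m)\ell_{m+n}$. We will also need the operators $t$ and $tNt$. Let $V_1$ be the span of $\ell_1$ and $t$, and let $V_2$ be the span of $\ell_2$ and $tNt$.

The operators $t$ and $N$ are infinitesimally symplectic and commute with $Q$ and $\dbar^*$. The same then holds for all the operators above. All of them are tangent to the cone $\mc L=\{-te^{h/t}\mid h\in\PV(X)[[t]]\}$, which is the graph of $\d I$ translated by $-t$ \cite[\S6]{CL12}. Indeed, at $x=-te^{h/t}$ the tangent space is $T=e^{h/t}\PV(X)[[t]]$. We have $x\in tT$, and $N(tT)\subset T$ because $N$ is a derivation plus a constant.

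Let $X$ be compact, let $\F=F+\sigma G$ be a dilaton quantization, and let $Z$ be the restriction of $e^{F[\infty]/\hbar}$ to harmonic fields. For an operator $A$ as above, let $\widehat A$ be the normally ordered quantization of its quadratic Hamiltonian on the harmonic part of $\mc S$, in the shifted variable $\phi-t$. Quantization preserves commutators up to an overall sign and a constant. The constant is zero unless the degrees in $t$ add up to zero, and
\begin{equation}\label{eq:cocycle}
[\widehat\ell_{-1},\widehat t\,]=\pm\tfrac12\chi(X).
\end{equation}
We add a constant to $\widehat\ell_0$ so that it is proportional to $[\widehat\ell_{-1},\widehat\ell_1]$.

\begin{theorem}\label{thm:virasoro}
The quantization $F$ satisfies the string equation, and $\widehat\ell_mZ=0$ for all $m\ge-1$.
\end{theorem}

Working modulo constants loses nothing here. Suppose that $\widehat AZ=c(\hbar)Z$, where $A$ has degree $m\neq0$ in $t$. We know that $\D Z$ is a field-independent multiple of $Z$, and $[\D,\widehat A]=0$. It follows that $c$ is independent of $\hbar$. As $c$ has Hodge weight $m$, it is zero.

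\subsection{}
Let $V$ be the vector field $\phi\mapsto[t^{-1}(\phi-t)]_+$, and let $q(\phi)=\frac12\Tr\phi_0^2$, where $\phi_0$ is the coefficient of $t^0$. The string operator of \cite[\S\S3, 11]{CL12} is $V-Y[L]+q/\hbar$. Here $Y[L]$ is the linear vector field $\int_0^L\dbar^*\partial e^{-u\Box}\phi_0\,\d u$.

This operator commutes with $\D$. It intertwines the renormalization group flow, because $V$ commutes with $\partial_{P(\eps,L)}$ and two propagators joined by $q$ give $\partial^2=0$. It commutes with $Q+\hbar\Delta_L$, because the three non-zero commutators are the vector fields $\partial\phi_0$, $\partial(1-e^{-L\Box})\phi_0$ and $\partial e^{-L\Box}\phi_0$, and these cancel. Finally $Y[L]$ has a small $L$ expansion in differential operators.

The string operator therefore defines a closed first-order deformation of $\F$, which vanishes in genus $0$. By (O2), the obstructions to its being exact lie in the groups $H^0(\Obs_{g,-1}(X))$ for $g\ge1$. These vanish by Proposition \ref{prop:obs}. This is the string equation, and restricting to harmonic fields at $L=\infty$ gives $\widehat\ell_{-1}Z=0$.

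\subsection{}
Now let $A\in V_m$ with $m=1$ or $2$, and allow $X$ to be non-compact. Let $\delta$ be a parameter of degree $1-2m$ and Hodge weight $-m$. Then $Q_\delta=Q+\delta A$ is a symplectic differential on $\mc S$ which preserves $\mc S_+$, and $[Q_\delta,\dbar^*]=\Box$. We repeat the construction of \cite[\S4]{CL12} with $Q_\delta$ in place of $Q$.

The kernel $\sum_{k\in\mathbb Z}(-1)^kK_L\,t^k\otimes t^{-1-k}$ is $Q_\delta$-closed. So
$$\Pi_L^\delta=Q_\delta\sum_{k<0}(-1)^kK_L\,t^k\otimes t^{-1-k}$$
lies in $\mc S_+\otimes\mc S_+$. It is closed and symmetric, it is a differential operator applied to $K_L$, and it equals $\Pi_L$ at $\delta=0$. Use $\Pi_L^\delta$ to define $\Delta_L$ and $P(\eps,L)$, and replace $Q$ by the vector field $\phi\mapsto Q_\delta(\phi-t)$. Then \eqref{eq:homotopy} and the commutation with $\D$ still hold. Since $A$ is tangent to $\mc L$, the functional $I$ solves the classical master equation over $\C[\delta]$.

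Call $A$ a \emph{symmetry} of $\F$ if $\F$ extends to a dilaton quantization of this theory over $\C[\delta]$. If so, and $X$ is compact, then the coefficient of $\delta$ in the master equation at $L=\infty$, restricted to harmonic fields, gives $\widehat AZ=0$.

\begin{lemma}\label{lem:symmetry}
For $m=1,2$ there is a non-zero $A_m\in V_m$, depending only on $d$, which is a symmetry of every dilaton quantization on every Calabi-Yau manifold containing a flat ball.
\end{lemma}
\begin{proof}
By (O2), the genus $g$ obstruction to extending $\F$ lies in $H^0(\Obs_{g,m}(X))$. For $g\ge2$ we have $m\le2g-2$, so this group is zero. The genus one obstruction $o(A)$ is linear in $A$. By Proposition \ref{prop:obs}(3), it lies in a space of dimension at most $1$, and it vanishes if its restriction to a small flat ball does. By Proposition \ref{prop:unique}, that restriction is independent of $X$ and $\F$. Since $\dim V_m=2$, the map $o$ has a kernel.
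\end{proof}

\subsection{}
To identify $A_1$, we test it on a manifold carrying a holomorphic vector field of non-zero divergence. Let $\Gamma=\mathbb Z_d$ act by scalars on a ball $B\subset\C^d$. Let $M\to B/\Gamma$ be the crepant resolution, an open subset of the total space of $\mc O_{\mathbb P^{d-1}}(-d)$. The volume form and the Euler field $E$ lift to $M$, and $\partial E=d$.

Regard $B/\Gamma$ as a neighbourhood of the singular point of the weighted projective space $Y=\mathbb P(1,\dots,1,d)$, and let $Y'\supset M$ be the resolution of $Y$. Choose an orbifold K\"ahler metric on $Y$ which is standard on $B/\Gamma$. Choose a K\"ahler metric on $Y'$ which agrees with it outside a compact subset of $M$. Then $M$ and $B/\Gamma$ have a common flat collar.

Let $T$ be one of the operators $1$, $\mu^2$, $E\partial$. Let $\Str(T)$ be the constant term, as $\eps\to0$, of the local supertrace of $Te^{-\eps\Box}$ integrated over $M$, minus $1/d$ times the same integral over $B$.

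\begin{lemma}\label{lem:index}
Up to the common sign $(-1)^d$,
$$\Str(1)=\frac{d^2-1}{d},\qquad \Str(\mu^2)=\frac{d^2-1}{12},\qquad \Str(E\partial)=-\frac{d^2-1}{12}.$$
\end{lemma}
The relation between the first two numbers is a case of the Libgober-Wood identity \cite{LibW}.
\begin{proof}
We pass to forms, which accounts for the sign. Let $p$ be the holomorphic degree, so that $\mu=d/2-p$ and $E\partial=\iota_E\partial$. Each $T$ extends to $Y$ and $Y'$ and commutes with $\dbar$. Its heat supertrace on either space is therefore its supertrace on Dolbeault cohomology. There $\iota_E\partial$ acts by zero. The cohomology of $Y'$ exceeds that of $Y$ by one class of type $(p,p)$ for each $0<p<d$.

Near the singular point, the heat kernel of $Y$ is the sum of the $\Gamma$-translates of the Euclidean one, up to $O(\eps^\infty)$. Thus $\Str(T)$ is the difference of the two cohomological supertraces, plus $1/d$ times the sum of the supertraces of $T\zeta^*e^{-\eps\Box}$ on $\C^d$, over $1\ne\zeta\in\Gamma$. For a scalar $\lambda\neq1$, a Gaussian integral gives
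$$\op{str}\bigl(y^p\lambda^*e^{-\eps\Box}\bigr)=\Bigl(\frac{1-y\lambda}{1-\lambda}\Bigr)^d .$$
Setting $y=1$ gives $\Str(1)=d-1+(d-1)/d$. Differentiating twice in $y$, and using $\sum_{j=1}^{d-1}\cot^2(\pi j/d)=(d-1)(d-2)/3$, we get
$$\Str(\mu^2)=\frac{d(d-1)(d-2)}{12}+\frac14\sum_{j=1}^{d-1}\Bigl(1-(d-1)\cot^2\frac{\pi j}d\Bigr)=\frac{d^2-1}{12}.$$
Finally, by cyclicity of the supertrace, $\iota_E\partial$ may be replaced by $-p[\partial,\iota_E]=-pL_E$. So we apply $-y\partial_y\,\lambda\partial_\lambda$, and obtain
$$\Str(\iota_E\partial)=\sum_{\zeta\ne1}\frac{\zeta}{(1-\zeta)^2}=-\frac{d^2-1}{12}.\qedhere$$
\end{proof}

\begin{proposition}\label{prop:L1}
$A_1$ is a multiple of $\ell_1$.
\end{proposition}
\begin{proof}
Write $A=A_1=x\ell_1+yt$. On $t^k\PV$ it acts as
\begin{equation}\label{eq:A}
t\bigl(x(k+\mu+\tfrac12)(k+\mu+\tfrac32)+y\bigr).
\end{equation}
The component of $Q_\delta$ from $t^{-1}\PV$ to $\PV$ is therefore
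$$\mathbf q=-\partial+\delta\bigl(x(\mu^2-\tfrac14)+y\bigr),$$
and $\Pi_L^\delta=-(\mathbf q\otimes1)K_L$.

Use minimal subtraction to parametrize genus one terms by local functionals $J$ over $\C[\sigma,\delta]$. The master equation becomes
\begin{equation}\label{eq:oneloop}
\mathbf dJ+\Theta=0 .
\end{equation}
Here $\mathbf d$ is the classical differential and $\Theta$ is the one-loop anomaly, which depends locally on the metric. By Proposition \ref{prop:exist} and Lemma \ref{lem:symmetry}, there are solutions $J_M$ on $M$ and $J_B$ on $B$. By averaging we make $J_B$ invariant under $\Gamma$.

On the collar, $J_M-J_B$ is a cocycle. It is exact, because $H^0(\Obs_{1,0})$ and $H^{-1}(\Obs_{1,1})$ vanish. Cut off a Lagrangian density for a primitive, and subtract its coboundary from $J_M$. Then $J_M=J_B$ on a smaller collar.

We can now evaluate the Taylor coefficients $J_n$ of $J_M-\frac1dJ_B$ on the fields $1,t,t^2,E,tE$, by cutting these off in the collar. The result does not depend on how the inputs are modified there. The same applies to $\Theta$. So \eqref{eq:oneloop} holds for these evaluations with no boundary terms. Set $\sigma=0$.

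Let $\alpha\in\PV$ be even, possibly with an auxiliary odd coefficient. The only one-loop graph with the single input $\alpha$ has one cubic vertex. The only one with inputs $(t\alpha,1)$ has one quartic vertex, since the cubic vertex admits no descendants. Both vertices have coefficient $1$, and in both cases $\Theta$ is the finite part of $\Delta_\eps I$. So, for a universal constant $c\ne0$, the corresponding components of \eqref{eq:oneloop} are
\begin{align*}
J_1(Q_\delta\alpha)-\delta J_2(At,\alpha)+c\Str(\alpha\mathbf q)&=0,\\
J_2(Q(t\alpha),1)+c\Str(\alpha\mathbf q)&=0\pmod\delta .
\end{align*}
Here $At$ means $A$ applied to the field $t\cdot1$.

First take $\delta=0$ and $\alpha=\eta E$ with $\eta$ odd. Then $Q\alpha=d\eta t$ and $\alpha\mathbf q=-\eta E\partial$, so
$$J_1(t)=J_2(t^2,1)=\tfrac cd\Str(E\partial)\pmod\delta.$$
Next take $\alpha=1$, on which $\mu=-d/2$. By \eqref{eq:A}, the coefficient of $\delta$ in the first equation gives
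$$x\,\frac{d-3}{d}\Str(E\partial)+x\Str(\mu^2-\tfrac14)+y\Str(1)=0 .$$
By Lemma \ref{lem:index}, the first two terms cancel and $\Str(1)\neq0$. Hence $y=0$.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{thm:virasoro}]
The correlators do not depend on the metric, so we may assume that $X$ contains a flat ball. We have shown that $\widehat\ell_{-1}Z=\widehat\ell_1Z=0$.

Write $A_2=x\ell_2+y\,tNt$. Since $[\ell_{-1},A_2]=3x\ell_1+yt$, we get $y\,\widehat tZ=0$. By \eqref{eq:cocycle}, $y\chi(X)=0$. Now $y$ depends only on $d$. A smooth hypersurface of degree $n=d+2$ in $\mathbb P^{d+1}$ is Calabi-Yau, with Euler characteristic $n+((1-n)^n-1)/n\neq0$. Hence $y=0$, and $\widehat\ell_2Z=0$ on every $X$. The operators $\ell_{-1},\ell_1,\ell_2$ generate all the $\ell_m$.
\end{proof}

\appendix
\section{The obstruction group in higher dimension}

This Appendix proves Theorem \ref{thm:vanishing}. The argument is purely algebraic.

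\subsection{}
By the Poincar\'e lemma, the cohomology of $(R,\partial)$ is spanned by $\theta_1\cdots\theta_d$, and $\mathfrak s=\partial R$ consists of all divergence-free $k$-vector fields with $0\le k<d$. The brackets $l_n$ with $n\geq2$ take values in $\mathfrak s$. Thus
$$\g'=\mathfrak s\oplus\C[[t]]\,\theta_1\cdots\theta_d$$
is a quasi-isomorphic subalgebra of $\g$. On $\mathfrak s$ only $l_2$ survives, and it is the Schouten bracket. (Modulo its centre, $\mathfrak s$ is the Lie superalgebra $SHO(d,d)$ of \cite{Kac}.)

Let $A$ be the algebra of polynomial cochains of $\mathfrak s$. Each $A^k_{a,b}$ is finite-dimensional, since its elements have $b+k$ inputs of total degree $a+k$ in $z$.

\begin{lemma}\label{lem:reduce}
It suffices to prove Theorem \ref{thm:vanishing} for the reduced cohomology of $A$.
\end{lemma}
\begin{proof}
The coordinates dual to $t^m\theta_1\cdots\theta_d$ are cocycles of $\g'$, of degree $d$ and scaling weight $-d$. Filter $C^*(\g')$ by powers of the ideal they generate. This filtration is finite in each degree. In scaling weight $a$, its $q$th graded piece is a product of complexes $A_{a+qd,b'}$ shifted up by $qd$. Assume the theorem for $A$. For $a\ge0$ and $q\ge1$ these pieces have no cohomology below degree $3d$. So restriction to $\mathfrak s$ is injective on $H^k_{a,b}$ for $k<3d$, and $2d+1<3d$.
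\end{proof}

The degree $0$ part of $A$ is the polynomial ring $P=\C[f_\alpha]$ on the derivatives at the origin of a function $f$. We write $u$, $f_i$, $f_{ij}$ for those of order $0$, $1$, $2$. We call the other generators of $A$ \emph{ghosts}. Those of degree $1$ are the Taylor coefficients $\xi^j,\xi^j_i,\dots$ of a divergence-free vector field $\xi$. We choose signs so that $\d f=\xi(f)$. In particular
$$\d u=\sum_j\xi^jf_j,\qquad \d f_i=\sum_j\bigl(\xi^jf_{ij}+\xi^j_if_j\bigr).$$

\subsection{Away from critical points}
For a non-empty $J\subset\{1,\dots,d\}$, a subscript $J$ will mean that $f_j$ is inverted for all $j\in J$. Let $T=\C[f_1,\dots,f_d]$. The inclusion $T\subset A$ extends to a map of differential graded algebras from the algebraic de Rham complex $\Omega^*(T)$.

\begin{proposition}\label{prop:regular}
The map $\Omega^*(T_J)\to A_J$ is a quasi-isomorphism in every scaling weight $a\ge0$.
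\end{proposition}
\begin{proof}
Let $B\subset A_J$ be generated over $T_J$ by all the generators except $u$. It is a subcomplex, since constant functions are central. Put $\eta_0=\d u\in B$ and $B'=\Omega^*(T_J)\otimes\wedge[\eta_0]$. It suffices to show that $B'\to B$ is a quasi-isomorphism for $a\ge0$. Indeed, filtering by degree in $u$ then shows the same for $\Omega^*(T_J[u])=B'[u]\to B[u]=A_J$.

Define the \emph{length} of a monomial of $B$ to be its degree in the generators other than $f_1,\dots,f_d$. The differential does not decrease length. The weight $a-b$ is $0$ on $f_i$, at least $1$ on $f_\alpha$ for $|\alpha|\ge2$, and at least $-1$ on ghosts. So length is at most $a-b+2k$ on $B^k_{a,b}$, and the length filtration is finite there.

The associated graded differential is $T_J$-linear. On generators it is dual to the bracket with the linear function $\lambda=\sum f_iz_i$. Let $Z^k$ be the closed polynomial $k$-forms in $z$, with coefficients in $T_J$. In terms of forms, the bracket with $\lambda$ is the complex
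\begin{equation}\label{eq:forms}
Z^1\xrightarrow{\d\lambda\wedge}Z^2\xrightarrow{\d\lambda\wedge}\cdots\xrightarrow{\d\lambda\wedge}Z^d .
\end{equation}
Over $T_J$ we can complete $\lambda$ to linear coordinates $(\lambda,y)$, so this complex is extended from $\C$. A closed $k$-form killed by $\d\lambda$ is $\d\lambda\wedge\beta$, where $\beta$ involves only the $\d y_i$ and $\d_y\beta=0$. If $k\ge2$ then $\beta=\d_y\beta'$, and the form is $\d\lambda\wedge\d\beta'$. So the only cohomology of \eqref{eq:forms} is the free module on the forms $\lambda^m\d\lambda\in Z^1$.

The generators of $B$ are dual to the quotient of \eqref{eq:forms} by the affine functions in $Z^d$. Their cohomology $H$ is therefore an extension of free $T_J$-modules
$$0\to\langle\eta_0,\eta_1,\dots,\eta_d\rangle\to H\to\langle\gamma_0,\gamma_1,\dots\rangle\to0 .$$
Here $\eta_i=\sum_j\xi^j_if_j$ is the leading term of $\d f_i$, and $\gamma_m$ is dual to $\lambda^m\d\lambda$. It follows that $B'\to B$ is injective, and that the first page of the spectral sequence of $B/B'$ is $\Sym_{T_J}(H)/\wedge_{T_J}[\eta_0,\dots,\eta_d]$.

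Choose $j\in J$ and $i\neq j$, and put
$$w=d\cdot z_i\Bigl(\partial_{z_i}-\frac{f_i}{f_j}\partial_{z_j}\Bigr),\qquad v=E-w .$$
Then $w(\lambda)=0$ and $\op{div}w=d$, so $v$ is divergence-free and $v(\lambda)=\lambda$. Let $\iota_v$ be the odd derivation of $A_J$ which sends $\xi$ to $v$ and kills the other generators. It preserves $B$ and $B'$, since $\iota_v\d f_l=f_l$ and $\iota_v\eta_0=0$. The derivation $S=W-[\d,\iota_v]$ thus acts on the weight $a$ cohomology of $B/B'$ by $a$.

On the other hand, Cartan's formula shows that $S$ acts on generators as the transpose of the Lie derivative $L_w$, plus a term $-\d v$ on the linear part of $\xi$. Here $\d v$ is the differential of the coefficients of $v$, so it is a $T_J$-combination of the $\d f_l$. Hence $S$ kills $B'$ and preserves the length filtration. On the polyvector field corresponding to $\lambda^m\d\lambda$, the operator $L_w$ acts by $-\op{div}w=-d$. So $S$ acts by $0$ on the $\eta_l$, and by $-d$ on the $\gamma_m$ modulo the $\eta_l$.

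In each degree, $S$ is therefore triangular on the first page, with eigenvalues among $-d,-2d,\dots$. If $a\ge0$, then $S-a$ is invertible on the weight $a$ cohomology of $B/B'$. It is also zero there, so this cohomology vanishes.
\end{proof}

\subsection{The critical locus}
Consider the local cohomology module
$$\mc N=P[f_1^{-1},\dots,f_d^{-1}]\Big/\sum_iP[f_j^{-1}:j\ne i],$$
and let $\mc K=\mc N\otimes_PA$ be the corresponding complex. There is an exact \v Cech sequence of complexes
$$0\to A\to\bigoplus_{|J|=1}A_J\to\cdots\to\bigoplus_{|J|=d}A_J\to\mc K\to0 .$$
Compare it with the same sequence for $\Omega^*(T)$. There the first term has cohomology $\C$, and the cohomology of the last term is spanned by
$$\nu=\frac{\d f_1\cdots\d f_d}{f_1\cdots f_d}.$$
By Proposition \ref{prop:regular}, in scaling weights $a\ge0$ we have
\begin{equation}\label{eq:cone}
H^k_{red}(A)\cong H^{k-d}\bigl(\op{Cone}(\C\nu\to\mc K)\bigr).
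\end{equation}

Let $P'=\C[f_\alpha:|\alpha|\neq1]$, let $p_i=\partial/\partial f_i$, and let $\mathbf e=(f_1\cdots f_d)^{-1}$. Then $\mc N=P'[p_1,\dots,p_d]\,\mathbf e$ is free of rank one. Filter it by degree in $p$. Multiplication by $f_i$ lowers this degree. The total derivative $\partial_j=\sum f_{\alpha+j}\,\partial/\partial f_\alpha$ raises it by at most one, and its leading term is multiplication by
$$y_j=\sum_if_{ij}p_i .$$
Put $\mc M=\mc N/\sum\partial_j\mc N$. These definitions, and Lemmas \ref{lem:ci} and \ref{lem:res}, apply also when $d=1$.

\begin{lemma}\label{lem:ci}
The $y_j$ form a regular sequence and generate a radical ideal. Their zero set has two components: $\{p=0\}$, and the closure $\mc Y$ of the part where $p\neq0$.
\end{lemma}
\begin{proof}
For $p\ne0$, the map from symmetric matrices $(f_{ij})$ to $(y_j)$ is a linear surjection. So over $p\ne0$ the zero scheme is a vector bundle of codimension $d$. The locus $p=0$ also has codimension $d$, and the zero scheme is smooth there when $(f_{ij})$ is invertible. A generically reduced complete intersection is reduced.
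\end{proof}

\begin{lemma}\label{lem:koszul}
$H^k(\mc K)=0$ for $k<d$. Taking the coefficient of $\xi^1\cdots\xi^d$ gives an injection $H^d(\mc K)\to\mc M$.
\end{lemma}
\begin{proof}
The only part of the differential which raises degree in $p$ is $\sum\xi^jy_j$. So the associated graded complex is the Koszul complex of the $y_j$, tensored with the algebra on the remaining ghosts. The Koszul complex has cohomology only in degree $d$. Induction on degree in $p$ proves the first claim.

Functions and constant vector fields form a subalgebra of $\mathfrak s$, so the remaining ghosts generate a subcomplex of $\mc K$. By the same argument, this subcomplex has no cohomology in degrees $\le d$. The quotient is $\mc N\otimes\wedge[\xi^1,\dots,\xi^d]$ with differential $\sum\xi^j\partial_j$, and its top cohomology is $\mc M$.
\end{proof}

\subsection{Residues}
A \emph{Morse germ} is a formal function $f$ with a non-degenerate critical point at $0$. Given $n\in\mc N$, substitute $\partial^\alpha f(z)$ for $f_\alpha$ and take the Grothendieck residue at $z=0$. Total derivatives have residue zero. With $D=\det(f_{ij})$, we obtain a map
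$$\res:\mc M\to P'[D^{-1}].$$
Using the first derivatives of $f$ as coordinates and integrating by parts gives, for $c\in P'$,
\begin{equation}\label{eq:res}
\res(c\,p^\beta\mathbf e)=(-\nabla)^\beta(c/D)\big|_{f_1=\dots=f_d=0},\qquad \nabla_i=D^{-1}\sum_jC_{ij}\partial_j,
\end{equation}
where $C$ is the adjugate of $(f_{ij})$.

\begin{lemma}\label{lem:res}
The map $\res$ is injective.
\end{lemma}
\begin{proof}
Represent a non-zero class by $n\in\mc N$ of least possible degree $r$ in $p$, with leading term $s(f,p)\mathbf e$. If $r=0$ then $\res n=s/D\ne0$. Suppose $r\ge1$. By minimality, $s$ is not in the ideal of the $y_j$. Since $s$ vanishes on $p=0$, Lemma \ref{lem:ci} shows that it does not vanish on $\mc Y$.

Put $\pi_i=\sum_jC_{ij}\partial_jD$. The most singular term of $-\nabla_i(c/D^k)$ is $kc\pi_i/D^{k+2}$. So \eqref{eq:res} gives
$$D^{2r+1}\res n\equiv(2r-1)!!\,s(f,\pi)\pmod D .$$
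At a general point $(f,p)$ of $\mc Y$, the kernel of $(f_{ij})$ is spanned by $p$, so $C_{ij}=\kappa p_ip_j$ with $\kappa\neq0$. Then $\pi=\kappa^2\bigl(\sum f_{ijk}p_ip_jp_k\bigr)p$ is a non-zero multiple of $p$. Hence $s(f,\pi)\ne0$.
\end{proof}

The image of $\nu$ in $\mc M$ is $D\mathbf e$, which has residue $1$. By \eqref{eq:cone} and Lemma \ref{lem:koszul}, in scaling weights $a\geq0$,
\begin{equation}\label{eq:top}
H^k_{red}(A)=0\ \text{ for }k<2d,\qquad H^{2d}(A)=H^d(\mc K)/\C\nu .
\end{equation}
This proves part (1) of Theorem \ref{thm:vanishing}. We also know that a class $\omega\in H^d(\mc K)$ is determined by the function $\res\omega$ on Morse germs.

\begin{lemma}\label{lem:invariant}
Let $\omega\in\mc K^d$ be a cocycle, $f$ a Morse germ, and $v$ a formal divergence-free vector field. Over $\C[s]/s^2$, the residue of $\omega$ on $f+sv(f)$ is independent of $s$.
\end{lemma}
\begin{proof}
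Send $f_\alpha$ to $\partial^\alpha(f+sv(f))(z)$. Send the vector field $\xi(\cdot)$ to $\sum\d z_j\,\theta_j+\d s\,v(z+\cdot)$, and send the higher ghosts to zero. This is a map of differential graded algebras from $A$ to forms in $z$ and $s$, and it passes to local cohomology. The image of $\omega$ is a closed form $\omega_0+\d s\wedge\omega_1$. So $\partial_s\omega_0=\d_z\omega_1$, which has residue zero.
\end{proof}

\subsection{Reduction to one variable}
Write $z=(x,x_2,\dots,x_d)$ and $q=\frac12\sum_{i\ge2}x_i^2$. The next lemma is a formal variant of Vey's isochore Morse lemma \cite{Vey}.

\begin{lemma}\label{lem:morse}
A volume-preserving formal change of coordinates brings any Morse germ to the form $h(x)+q$.
\end{lemma}
\begin{proof}
Use $SL_d$ to make the quadratic part $q'=cx^2+q$. Let $n\ge3$. By the flow of a divergence-free vector field $v$, we can add $v(q')$ to the degree $n$ term without changing lower terms. Take $v=(\partial_{z_j}\psi)\partial_{z_i}-(\partial_{z_i}\psi)\partial_{z_j}$ with $\psi$ of degree $n$. The resulting $v(q')$ span the image of the action of $\mathfrak{so}(q')$ on polynomials of degree $n$.

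This image is complementary to the invariants. The invariants are zero for odd $n$, and are spanned by $(q')^{n/2}$ for even $n$. In the even case $x^n$ also spans a complement, since it is not killed by the $(n/2)$th power of the Laplacian of $q'$.
\end{proof}

Let $\mc P=\C[e_0,e_1,\dots]$, where $e_k$ stands for $h^{(k)}(x)$, and let $\mc P'=\mc P[e_1^{-1}]$. We give $e_k$ \emph{degree} $1$ and \emph{order} $k$. Let $\partial_x$ be the total derivative. For $d=1$, the space $\mc M$ is $\mc P'/(\mc P+\partial_x\mc P')$. Let $\mc X$ be the derivation which commutes with $\partial_x$ and satisfies $\mc Xe_0=e_0e_1$. It generates the Hopf flow.

\begin{proposition}\label{prop:onevar}
Let $\omega\in H^d(\mc K)$ have weights $a=2d(g-1)$ and $b=b_g+m$. There is an element $\Phi\in\mc P'$, of order $2g-1$ and degree $m+2-2g$, such that
$$(\res\Phi)(h)=(\res\omega)(h+q),\qquad \mc X\Phi\in\mc P+\partial_x\mc P' .$$
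The class $\omega$ is determined by $\res\Phi$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:invariant}, $\res\omega$ is invariant under volume-preserving coordinate changes fixing $0$, since their finite jets form connected groups. The last claim thus follows from Lemma \ref{lem:morse}.

Represent the image of $\omega$ in $\mc M$ by a Laurent polynomial, and substitute the derivatives of $h(x)+q$ at the point $z$. The first derivatives are $e_1,x_2,\dots,x_d$. Let $\Phi\in\mc P'$ be the coefficient of $(x_2\cdots x_d)^{-1}$. It has the required residues, also over $\C[s]/s^2$.

The vector field
$$v=\Bigl(h+\frac{2q}{d-1}\Bigr)\partial_x-\frac{h'}{d-1}\sum_{i\ge2}x_i\partial_{x_i}$$
is divergence-free, and $v(h+q)=hh'$. By Lemma \ref{lem:invariant}, $\res(\mc X\Phi)=0$. By Lemma \ref{lem:res} for $d=1$, $\mc X\Phi\in\mc P+\partial_x\mc P'$.

It remains to compute the weights. The function $\res\omega$ is homogeneous of degree $b$ in $f$. By $SL_d$-invariance and the value of $a$, a linear coordinate change $\gamma$ multiplies it by $(\det\gamma)^{2g-2}$. Rescaling $x$ shows that $\res\Phi$ has order $2g-2$. The germ $c(h+q)$ is obtained from $ch+q$ by rescaling $x_2,\dots,x_d$ by $\sqrt c$. So $\res\Phi$ has degree $b-(d-1)(g-1)=m+2-2g$. In one variable, $\res$ preserves degree and lowers order by one. We may therefore replace $\Phi$ by its component of the stated order and degree.
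\end{proof}

\subsection{Completion of proof}
The last step uses the hodograph transformation, familiar from the study of quasi-triviality for the Hopf hierarchy \cite{DZ}.

\begin{lemma}\label{lem:hopf}
Let $\Phi\in\mc P'$ have order $n\ge1$. If $\mc X\Phi\in\partial_x\mc P'$, then $\Phi\in\partial_x\mc P'+\C\,e_2/e_1$.
\end{lemma}
\begin{proof}
Put $u=e_0$, $\partial_u=e_1^{-1}\partial_x$, $w_0=e_1^{-1}$ and $w_j=\partial_u^jw_0$. Then $\mc P'=\C[u,w_0^{\pm1},w_1,\dots]$, and each $w_j$ has order $-1$. Write $\Phi=e_1\Psi$, so that $\Psi$ is homogeneous of degree $1-n$ in the $w_j$.

The derivation $\mc X-e_0\partial_x$ kills $u$, commutes with $\partial_u$, and sends $w_0$ to $-1$. So it equals $-\partial/\partial w_0$, and
$$\mc X\Phi=\partial_x(e_0\Phi)-e_1\,\partial\Psi/\partial w_0 .$$
The hypothesis thus says that $\partial\Psi/\partial w_0\in\partial_u\mc P'$. Consider the variational derivative $\mc V=\sum_j(-\partial_u)^j\,\partial\Psi/\partial w_j$. This operation commutes with $\partial/\partial w_0$ and kills $\partial_u\mc P'$. So $\mc V$ is independent of $w_0$, and is a polynomial in $u,w_1,w_2,\dots$. It has degree $-n<0$ in the $w_j$. Hence $\mc V=0$.

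Let $w_k$ be the highest variable occurring in $\Psi$. If $k\geq1$, the coefficient of $w_{2k}$ in $\mc V$ is $\pm\partial^2\Psi/\partial w_k^2$, so $\Psi$ is affine in $w_k$. Integrating the coefficient of $w_k$ with respect to $w_{k-1}$, we can lower $k$ modulo $\partial_u\mc P'$. This fails only for a term $c(u)w_1/w_0$. So we may assume that
$$\Psi=c(u)\,w_1/w_0+c_1(u)\,w_0^{1-n},$$
with $c=0$ unless $n=1$. Then $\mc V=-c'(u)/w_0+(1-n)c_1(u)w_0^{-n}$. If $n>1$, this gives $\Psi=0$. If $n=1$, then $c$ is constant, $c_1(u)\in\partial_u\mc P'$, and $e_1w_1/w_0=-e_2/e_1$.
\end{proof}

Let $g\ge1$, and consider the space of all $\Phi\in\mc P'$ of order $2g-1$ and degree $m+2-2g$ with $\mc X\Phi\in\mc P+\partial_x\mc P'$. Send $\Phi$ to the class of $\mc X\Phi$ modulo $\partial_x\mc P'$. By Lemma \ref{lem:hopf}, the residue of an element of the kernel is a multiple of $\res(e_2/e_1)=1=\res\nu$. Proposition \ref{prop:onevar} and \eqref{eq:top} now give
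$$\dim H^{2d}_{2d(g-1),\,b_g+m}(A)\ \le\ \dim\bigl(\mc P/\partial_x\mc P\bigr)_{\text{order }2g,\ \text{degree }m+3-2g}.$$

If $m\le2g-2$, the degree on the right is at most $1$. The only possible monomial is then $e_{2g}=\partial_xe_{2g-1}$, so the space is zero. If $g=1$ and $m\ge1$, the monomials are $e_0^me_2$ and $e_0^{m-1}e_1^2$. They are related by $\partial_x(e_0^me_1)$, so the space has dimension $1$. Together with Lemma \ref{lem:reduce}, this proves part (2) of Theorem \ref{thm:vanishing}. \qed

\end{document}
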